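\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\m{\mathfrak{m}}
\def\EE{{\cal E}}
\def\e{\varepsilon}
\def\dd{{\sf d}}
\def\pf{\noindent{\it Proof.~}}
\def\qed{\hfill$\Box$\vskip6pt}
\def\sect#1#2{\vskip15pt\noindent{\bf #1. \ #2}\setcounter{section}{#1}%
\setcounter{theo}{0}\setcounter{equation}{0}\vskip5pt\noindent}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\begin{document}

\centerline{\Large\bf Coinvariants of Lie algebras related}
\centerline{\Large\bf to the rational Steenrod algebra}
\vskip12pt
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\small{\bf Abstract.} By theorems of Chevalley and Haiman, the coinvariants of the symmetric group $S_n$ in one and in two sets of variables have dimensions $n!$ and $(n+1)^{n-1}$. We show that these graded $S_n$-modules do not change when the power sums $\sum_ja(z_j)$ are replaced by the noncommuting operators $\sum_ja(z_j)(1+qE_j)$, where $E_j$ is the Euler operator of the $j$-th point. Here $q$ is any complex number not of the form $-s/b$ with integers $1\le s\le n$ and $b\ge s$. This proves Wood's rational hit conjecture, the conjecture of Hivert and Thi\'ery on $q$-harmonic polynomials, and its analogue for diagonal harmonics in two sets of variables. For one set of variables we also treat all reflection groups $G(m,r,n)$.}

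\sect{1}{Introduction}%
The hit problem asks for a minimal set of generators of a polynomial ring as a module over the Steenrod algebra. Wood \cite{W1,W2,W3} studied a version in characteristic zero, in which the Steenrod squares are replaced by the operators
\begin{equation}\label{wood}
L_k=\sum_{j=1}^nx_j^{k+1}\frac{\partial}{\partial x_j},\qquad k\ge1.
\end{equation}
They satisfy the relations of the positive part of the Virasoro algebra. His {\it rational hit conjecture} says that the quotient of $x_1\cdots x_n\Q[x_1,\dots,x_n]$ by the images of the $L_k$ is a graded regular representation of $S_n$, just like the ordinary coinvariant algebra.

Hivert and Thi\'ery \cite{HT} placed the two quotients in a one-parameter family, which was later extended to several sets of variables (see \cite{BGW,BBT}). We define it for $\ell=1$ or $2$ sets. Let $A=\C[x]$ if $\ell=1$ and $A=\C[x,y]$ if $\ell=2$, and let $\m\subset A$ be the ideal of polynomials without constant term. Let $R=A^{\otimes n}$ be the ring of polynomials in $n$ points $z_1,\dots,z_n$ of $\C^\ell$, where $z_j=x_j$ or $z_j=(x_j,y_j)$. The Euler operator $E_j$ multiplies a monomial by its degree in $z_j$. For $q\in\C$ put
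\begin{equation}\label{P}
P_a=\sum_{j=1}^na(z_j)(1+qE_j)\quad(a\in\m),\qquad M_q=R\Big/\sum_{a\in\m}P_aR .
\end{equation}
For homogeneous $a,b$ we have $[P_a,P_b]=q(\deg b-\deg a)P_{ab}$. So $M_q$ is the space of coinvariants of a Lie algebra of Witt type. It is a graded module over $S_n\times GL_\ell$. Under the pairing $\langle f,g\rangle=(f(\partial)g)(0)$, its graded dual is the space of {\it $q$-harmonic polynomials}
$$
H_q=\Big\{f\in R\ \Big|\ \sum_{j=1}^n(1+qE_j)\,a(\partial_{z_j})f=0\mbox{ for all }a\in\m\Big\}.
$$

For $q=0$, $M_0$ is the quotient of $R$ by the ideal generated by the $S_n$-invariants without constant term. If $\ell=1$, it is a graded regular representation \cite{C}. If $\ell=2$, it has dimension $(n+1)^{n-1}$ by Haiman's theorem \cite{H2}. Wood's quotient is $M_1$ for $\ell=1$, since $L_k(x_1\cdots x_nf)=x_1\cdots x_nP_{x^k}f$ when $q=1$.

Hivert and Thi\'ery conjectured for $\ell=1$ that $M_q\cong M_0$ if $q$ is formal, or is a complex number not of the form $-s/b$ with $s\in\{1,\dots,n\}$ and $b$ a positive integer. For formal $q$, specialization gives $\dim M_q\le\dim M_0$, and the difficulty is the opposite inequality. Partial results and computer evidence were obtained in \cite{HT}, by Bergeron, Garsia and Wallach \cite{BGW}, and by D'Adderio and Moci \cite{DM}. Bergeron, Borie and Thi\'ery \cite{BBT} formulated the conjecture for any number of sets of variables and for the groups $G(m,r,n)$. To our knowledge these conjectures have remained open.

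There is also closely related earlier work on the Lie algebra side. Feigin and Fuchs \cite{FF} studied the homology of the positive part of the Virasoro algebra with coefficients in a tensor product of $n$ density modules. Under a non-resonance hypothesis they found, by a determinant computation, a system of $n!$ monomial generators of such a product. The case $\ell=1$ below therefore overlaps with their work, in particular as regards the upper bound. We do not use their results.

Set
\begin{equation}\label{E}
\EE_n=\{-s/b\mid s,b\in\Z,\ 1\le s\le n,\ b\ge s\}\subset[-1,0).
\end{equation}
Our main result is the following.

\begin{theo}\label{main}
Let $\ell\in\{1,2\}$ and $q\in\C\setminus\EE_n$. Then $M_q\cong M_0$ as graded $S_n\times GL_\ell$-modules. In particular:
\begin{itemize}\parskip-3pt
\item[\rm(1)] if $\ell=1$, then $H_q$ is a graded regular representation of $S_n$ with Hilbert series $\prod_{k=1}^n(1+t+\cdots+t^{k-1})$;
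\item[\rm(2)] if $\ell=2$, then $H_q$ is isomorphic, as a bigraded $S_n$-module, to the space of diagonal harmonics, and $\dim H_q=(n+1)^{n-1}$.
\end{itemize}
\end{theo}

The case of formal $q$ follows by taking $q$ transcendental. Thus (1) proves the conjectures of Wood and of Hivert and Thi\'ery, and (2) proves the conjecture of \cite{BBT} for $S_n$ and two sets of variables. The proof also solves the rational hit problem explicitly and covers the groups $G(m,r,n)$.

\begin{coro}\label{cor1}
Let $\ell=1$ and $q\notin\EE_n$. The monomials $x_1^{c_1}\cdots x_n^{c_n}$ with $0\le c_j\le n-j$ form a basis of $M_q$. Consequently, the quotient of $\Q[x_1,\dots,x_n]$ by the images of the operators \eqref{wood} has the basis
$$
x_{i_1}^{c_1}\cdots x_{i_s}^{c_s},\qquad 0\le s\le n,\quad i_1<\cdots<i_s,\quad 1\le c_t\le t .
$$
\end{coro}

\begin{coro}\label{cor2}
Let $\ell=1$ and $q\notin\EE_n$, and let $r$ divide $m$. Then
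$$
R\Big/\Big(\sum_{k\ge1}P_{x^{km}}R+(x_1\cdots x_n)^{m/r}R\Big)
$$
is isomorphic, as a graded $G(m,r,n)$-module, to the coinvariant algebra of $G(m,r,n)$.
\end{coro}

Exceptional values of $q$ were already observed in \cite{HT}. We include a short proof of the next statement because it shows that, for $n\ge2$, at most finitely many values can be removed from $\EE_n$.

\begin{prop}\label{sharp}
Let $n\ge2$ and $q=-s/b$ with integers $1\le s\le n\le b$. Then $M_q\not\cong M_0$ as graded $S_n\times GL_\ell$-modules.
\end{prop}

For $n=2,3,4$ these values exhaust $\EE_n$. For larger $n$ we do not decide the finitely many remaining values, the first being $q=-3/4$ for $n=5$. Nor do we settle the conjecture of \cite{BBT} for three or more sets of variables, or for two sets when $m>1$.

The method resembles a step in the classification by Su, Xia and Xu \cite{SXX} of quasifinite modules over a Lie algebra related to Block type. In \cite[Lemma 3.2]{SXX}, a characteristic polynomial is used to show that a certain ideal acts nilpotently. If that ideal acted nontrivially it would also act surjectively, so it acts as zero. Our argument concerns the obstructions to the exactness of a complex which computes $M_q$. The characteristic polynomials $\prod_{j\in T}(X-x_j)$ show that the differences $x_i-x_j$ act nilpotently on the obstructions. A freeness property shows that they act injectively on all obstructions but one. The last one is removed by the characteristic polynomial of all $n$ points, which makes the grading operator available although it does not belong to the Lie algebra.

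For $\ell=2$ the freeness property comes from Haiman's polygraph theorem \cite{H1}, and at $q=0$ our complex is a relative of the Koszul complexes in \cite{H2}. Its differential is modelled on that of Rinehart \cite{R}. The combination of a depth estimate with an Euler homotopy is familiar from the logarithmic comparison theorem \cite{CNM}.

\sect{2}{Preliminaries}%
Write $[n]=\{1,\dots,n\}$. We shall need a separate weight for each point. For $w=(w_1,\dots,w_n)\in\C^n$ and $q\in\C$, put $w_T=\sum_{j\in T}w_j$ and
\begin{equation}\label{Pw}
\theta_j=w_j+qE_j,\qquad P_a=\sum_{j=1}^na(z_j)\,\theta_j,\qquad M(w,q)=R\Big/\sum_{a\in\m}P_aR .
\end{equation}
The operators $\theta_j$ commute. For $w=(1,\dots,1)$ we recover \eqref{P}.

\begin{defi}\label{adm}\rm
The pair $(w,q)$ is called {\it admissible} if all $w_j$ are nonzero and
$$
w_T+qe\ne0\quad\mbox{for every nonempty $T\subset[n]$ and every integer $e\ge|T|$.}
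$$
\end{defi}

For $w=(1,\dots,1)$, admissibility means exactly that $q\notin\EE_n$. The restriction of an admissible pair to a subset of the points is admissible.

Recall the Virasoro modules of the intermediate series $A_{\alpha,\beta}$, with basis $\{v_i\mid i\in\Z\}$ and action $L_kv_i=(\alpha+i+\beta k)v_{i+k}$. The map $v_i\mapsto(\alpha+i)v_i$ is a homomorphism $A_{\alpha,0}\to A_{\alpha,1}$. A tensor product of such maps lets us reverse the order of the two factors in $P_a$.

\begin{lemm}\label{theta}
Let $(w,q)$ be admissible. Put $\Theta=\theta_1\cdots\theta_n$ and $P'_af=\sum_j\theta_j\big(a(z_j)f\big)$. Then $\Theta$ multiplies each monomial by a nonzero scalar, and $\Theta P_a=P'_a\Theta$. Hence $\Theta$ induces a graded isomorphism
$$
M(w,q)\cong R\Big/\sum_{a\in\m}P'_aR ,
$$
which commutes with $S_n\times GL_\ell$ if $w=(1,\dots,1)$.
\end{lemm}
\pf Admissibility gives $w_j+qe\ne0$ for all $e\ge0$. Since $\theta_i$ commutes with $a(z_j)$ for $i\ne j$, we have $\Theta\,a(z_j)\,\theta_j=\theta_j\,a(z_j)\,\Theta$. Now sum over $j$.\qed

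For $\ell=2$ we use the following theorem of Haiman \cite[Theorem 4]{H1}, with the names of the two coordinates exchanged.

\begin{theo}\label{haiman}
Let $z_0,\dots,z_n,v_1,\dots,v_p$ denote points of $\C^2$, with $z_j=(x_j,y_j)$. Let $Z\subset(\C^2)^{n+1}\times(\C^2)^p$ be the union of the subspaces
$$
\{v_1=z_{j_1},\ \dots,\ v_p=z_{j_p}\},\qquad (j_1,\dots,j_p)\in\{0,\dots,n\}^p .
$$
Then the reduced coordinate ring $\C[Z]$ is a free $\C[x_0,\dots,x_n]$-module.
\end{theo}

We also need a form of the acyclicity lemma of Peskine and Szpiro \cite{PS}. A sequence $t_1,t_2,\dots$ is called {\it regular} on a module $N$ if each $t_k$ is injective on $N/(t_1,\dots,t_{k-1})N$.

\begin{lemm}\label{depth}
Let $C=(C^0\to C^1\to\cdots)$ be a complex of modules over a commutative ring, and let $t_1,\dots,t_{r+1}$ be regular on every $C^i$. Suppose that $t_1,\dots,t_r$ act locally nilpotently on every $H^i(C)$. Then $H^i(C)=0$ for $i<r$, and $t_{r+1}$ is injective on $H^r(C)$.
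\end{lemm}
\pf For $r=0$ use $H^0(C)\subset C^0$. Let $r\ge1$ and $\bar C=C/t_1C$. There is an exact sequence
$$
H^{i-1}(C)\to H^{i-1}(\bar C)\to H^i(C)\stackrel{t_1}{\longrightarrow}H^i(C).
$$
It shows that $\bar C$ and $t_2,\dots,t_{r+1}$ satisfy the hypotheses with $r-1$ in place of $r$. By induction, $H^i(\bar C)=0$ for $i<r-1$, and $t_{r+1}$ is injective on $H^{r-1}(\bar C)$. So for $i<r$ the element $t_1$ is both injective and locally nilpotent on $H^i(C)$, and $H^i(C)=0$.

The kernel of $t_1$ on $H^r(C)$ is then isomorphic to $H^{r-1}(\bar C)$. Hence $t_1$ and $t_{r+1}$ have no common kernel in $H^r(C)$. As $t_1$ is locally nilpotent on the kernel of $t_{r+1}$, this kernel is zero.\qed

\sect{3}{Proof of the main theorem}%
We construct a resolution of $M(w,q)$ whose terms do not depend on $(w,q)$. Let
$$
\Omega=R\otimes\Lambda(\e_1,\dots,\e_n)=\bigoplus_{p=0}^n\Omega_p,\qquad
\dd=\sum_{j=1}^n\theta_j\frac{\partial}{\partial\e_j}:\ \Omega_p\to\Omega_{p-1},
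$$
where $p$ is the exterior degree. Then $\dd^2=0$. The word {\it degree} alone will mean the polynomial degree in $R$, which $\dd$ preserves.

For $a\in\m$ and $B\subset[n]$ put
$$
\eta_{a,B}=\sum_{j\in B}a(z_j)\e_j,\qquad \eta_a=\eta_{a,[n]}.
$$
Let $K=\bigoplus_pK_p$ be the $R$-subalgebra of $\Omega$ generated by all $\eta_a$. For a set partition $\pi$ of $[n]$, let $K^\pi$ be the $R$-subalgebra generated by all $\eta_{a,B}$ with $B$ a block of $\pi$. Then $K\subset K^\pi\subset K^{\pi'}$ whenever $\pi'$ refines $\pi$. Moreover
\begin{equation}\label{tensor}
K^\pi=\bigotimes_{B\in\pi}K(B),
\end{equation}
where $K(B)$ is the algebra $K$ formed with the points of $B$ only, and the tensor product is over $\C$. We write $\pi\wedge\tau$ for the coarsest common refinement of $\pi$ and $\tau$.

\begin{lemm}\label{complex}
Each $K^\pi$ is stable under $\dd$, and \eqref{tensor} is a tensor product of complexes. If $(w,q)$ is admissible, then $H_0(K,\dd)\cong M(w,q)$.
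\end{lemm}
\pf The operator $\xi_a=\sum_ja(z_j)E_j$ is an even derivation of $\Omega$. For homogeneous $b\in\m$ we have $\xi_a\eta_b=(\deg b)\eta_{ab}$, so $\xi_a$ preserves $K$. Let $f\in R$ and $a_1,\dots,a_p\in\m$, and let $\gamma_k$ be the product $\eta_{a_1}\cdots\eta_{a_p}$ with the $k$-th factor omitted. Then
\begin{eqnarray*}
\dd(f\eta_{a_1}\cdots\eta_{a_p})&=&\sum_{k=1}^p(-1)^{k-1}\sum_{j=1}^n\theta_j\big(a_k(z_j)f\gamma_k\big)\\
&=&\sum_{k=1}^p(-1)^{k-1}\big((P'_{a_k}f)\gamma_k+qf\,\xi_{a_k}\gamma_k\big),
\end{eqnarray*}
which lies in $K$. The same holds for each $K(B)$. The $j$-th summand of $\dd$ acts only on the factor of \eqref{tensor} with $j\in B$, which gives the first assertion. Finally $K_0=R$ and $\dd(f\eta_a)=P'_af$, so the second follows from Lemma \ref{theta}.\qed

Put $S=\C[x_1,\dots,x_n]\subset R$. For $T\subset[n]$ let
$$
\chi_T(X)=\prod_{j\in T}(X-x_j)\in S[X]
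$$
be the characteristic polynomial of the diagonal matrix with entries $x_j$, $j\in T$.

\begin{lemm}\label{char}
\begin{itemize}\parskip-3pt
\item[\rm(1)] The element $\omega=x_1\cdots x_n(\e_1+\cdots+\e_n)$ lies in $K_1$.
\item[\rm(2)] Let $\tau=\{T,T'\}$ be a partition of $[n]$ into two blocks, and let $u_\tau=\prod_{i\in T,\,j\in T'}(x_i-x_j)$. Then $K^\pi[u_\tau^{-1}]=K^{\pi\wedge\tau}[u_\tau^{-1}]$ for every $\pi$.
\end{itemize}
\end{lemm}
\pf (1) Write $\chi_{[n]}=\sum_{k=0}^nc_kX^k$. Since $\chi_{[n]}(x_j)=0$ for all $j$,
$$
\sum_{k=1}^nc_k\eta_{x^k}=-c_0(\e_1+\cdots+\e_n)=(-1)^{n+1}\omega .
$$

(2) Up to sign, $u_\tau$ is the resultant of $\chi_T$ and $\chi_{T'}$. So $u_\tau=F\chi_T+G\chi_{T'}$ for some $F,G\in S[X]$. The polynomial $G\chi_{T'}=\sum_kg_kX^k$ takes the value $u_\tau$ at $x_i$ for $i\in T$, and vanishes at $x_j$ for $j\in T'$. Hence for $B\in\pi$ and $a\in\m$,
$$
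u_\tau\,\eta_{a,B\cap T}=\sum_kg_k\,\eta_{x^ka,B}\in K^\pi .
$$
Also $\eta_{a,B\cap T'}=\eta_{a,B}-\eta_{a,B\cap T}$. Thus all generators of $K^{\pi\wedge\tau}$ lie in $K^\pi[u_\tau^{-1}]$.\qed

\begin{lemm}\label{proj}
Each $K^\pi_p$ is a projective $S$-module.
\end{lemm}
\pf By \eqref{tensor} it suffices to treat $K_p$.

Let $\ell=1$. Division by $X\chi_{[n]}(X)$ shows that $\eta_x,\dots,\eta_{x^n}$ span $K_1$ over $R=S$. They are linearly independent over the field of fractions of $R$, by the Vandermonde determinant. So their products $\eta_{x^{k_1}}\cdots\eta_{x^{k_p}}$ with $k_1<\cdots<k_p$ form a basis of $K_p$.

Let $\ell=2$, and let $Z$ be as in Theorem \ref{haiman}. Subtracting $z_0$ from all the other points gives $Z\cong\C^2\times Z'$, where $Z'$ is the same union of subspaces with $z_0=0$. Thus $\C[Z]=\C[x_0,y_0]\otimes\C[Z']$. This ring is free over $\C[x_1-x_0,\dots,x_n-x_0]$, and $x_j-x_0$ acts as $x_j$ on the second factor. So $\C[Z']$, being a direct summand, is projective over $S$.

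Restriction to the subspaces embeds $\C[Z']$ in the $R$-module of all functions $\varphi:\{0,\dots,n\}^p\to R$. The image is the $R$-span of the functions
\begin{equation}\label{fun}
(j_1,\dots,j_p)\mapsto a_1(z_{j_1})\cdots a_p(z_{j_p}),\qquad a_1,\dots,a_p\in A,\quad z_0=0 .
\end{equation}
Let $\Pi$ be the product of the $p$ commuting idempotents $\varphi\mapsto\varphi-\varphi|_{j_k=0}$, followed by antisymmetrization in $j_1,\dots,j_p$. It is an $R$-linear idempotent. It sends \eqref{fun} to
$$
(j_1,\dots,j_p)\mapsto\frac1{p!}\det\big(\bar a_k(z_{j_l})\big)_{k,l=1}^p,\qquad \bar a_k=a_k-a_k(0)\in\m ,
$$
so it preserves $\C[Z']$. This determinant vanishes if some $j_l$ is $0$. For $1\le j_1<\cdots<j_p$ it is the coefficient of $\e_{j_1}\cdots\e_{j_p}$ in $\eta_{\bar a_1}\cdots\eta_{\bar a_p}$. Therefore $K_p$ is isomorphic to the direct summand $\Pi\,\C[Z']$ of $\C[Z']$.\qed

The next lemma is the main step.

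\begin{lemm}\label{exact}
If $(w,q)$ is admissible, then $H_p(K,\dd)=0$ for all $p\ge1$.
\end{lemm}
\pf We use induction on $n$. For $n=1$ the complex is $\theta_1:\m\to A$, which is injective. Let $n\ge2$. By induction, \eqref{tensor} and the K\"unneth formula,
\begin{equation}\label{ind}
H_p(K^\pi,\dd)=0\quad\mbox{if $p\ge1$ and $\pi$ has at least two blocks.}
\end{equation}

Let ${\cal T}$ be the set of partitions of $[n]$ into two blocks, with a fixed total order. For $I\subset{\cal T}$ let $\pi(I)=\bigwedge_{\tau\in I}\tau$, where $\pi(\emptyset)$ has one block. Put
$$
C^i_p=\bigoplus_{I\subset{\cal T},\ |I|=i}K_p^{\pi(I)} .
$$
Define $\delta:C^i_p\to C^{i+1}_p$ as for a \v Cech complex: for $\tau\notin I$, its component from $I$ to $I\cup\{\tau\}$ is the inclusion multiplied by $(-1)^{|\{\sigma\in I\mid\sigma<\tau\}|}$. Then $\delta^2=0$. The map $\delta$ preserves degrees, and commutes with $\dd$ and with left multiplication by elements of $K$. Let ${\rm Tot}$ be the total complex of this finite double complex, with $C^i_p$ placed in cohomological degree $i-p$.

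By \eqref{ind}, the subcomplex of ${\rm Tot}$ formed by the terms with $i\ge1$ has cohomology only in cohomological degrees $\ge1$. The quotient by it is $C^0=K$. The long exact sequence gives
\begin{equation}\label{tot}
H_p(K,\dd)\cong H^{-p}({\rm Tot})\quad\mbox{for }p\ge1 .
\end{equation}

Next we fix $p$ and study the complex of $R$-modules $(C_p,\delta)$. Let $\tau\in{\cal T}$. By Lemma \ref{char}(2), all components from $I$ to $I\cup\{\tau\}$ become bijective after inverting $u_\tau$. So $C_p[u_\tau^{-1}]$ is, up to a shift, the cone of an isomorphism, and is exact. Hence every $u_\tau$ acts locally nilpotently on $H^i(C_p,\delta)$.

The common zero set of the $u_\tau$ in $\C^n$ is the line $x_1=\cdots=x_n$. Indeed, at any other point $u_\tau\ne0$ for the partition with $T=\{i\mid x_i=x_1\}$. By the Nullstellensatz, all differences $x_k-x_l$ act locally nilpotently on $H^i(C_p,\delta)$. On the other hand, for each $j$ the sequence
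$$
x_1-x_2,\ \dots,\ x_{n-1}-x_n,\ x_j
$$
is regular on every $C^i_p$, by Lemma \ref{proj}. Put $Q_p=H^{n-1}(C_p,\delta)$. Lemma \ref{depth} with $r=n-1$ gives
\begin{equation}\label{van}
H^i(C_p,\delta)=0\ \mbox{ for }i<n-1,\qquad x_1\cdots x_n\mbox{ is injective on }Q_p .
\end{equation}

Consider the spectral sequence of ${\rm Tot}$ whose first page is $H^i(C_p,\delta)$. Since $p\le n$, \eqref{van} leaves only one term with $i-p<0$, namely $Q_n$. By \eqref{tot}, it remains to show that the induced map $\dd:Q_n\to Q_{n-1}$ is injective.

Let $\zeta=f\e_1\cdots\e_n$ with $f$ homogeneous of degree $e$. Then
$$
(\e_1+\cdots+\e_n)\,\dd\zeta=\sum_j\theta_j\zeta=(w_{[n]}+qe)\zeta ,
$$
and therefore
\begin{equation}\label{euler}
\omega\,\dd\zeta=(w_{[n]}+qe)\,x_1\cdots x_n\,\zeta .
\end{equation}
By Lemma \ref{char}(1), multiplication by $\omega$ induces a map $Q_{n-1}\to Q_n$. So \eqref{euler} also holds for every class $\zeta\in Q_n$ of degree $e$. The generators $\eta_{a,B}$ have no term of degree zero, so $K^\pi_n$, and hence $Q_n$, is concentrated in degrees $e\ge n$. For these degrees $w_{[n]}+qe\ne0$ by admissibility. Thus $\dd\zeta=0$ implies $x_1\cdots x_n\zeta=0$, and then $\zeta=0$ by \eqref{van}.\qed

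\noindent{\it Proof of Theorem \ref{main}.~}By Lemmas \ref{complex} and \ref{exact}, for every admissible pair there is an exact sequence of graded spaces
\begin{equation}\label{res}
0\to K_n\to\cdots\to K_1\to K_0\to M(w,q)\to0 .
\end{equation}
The spaces $K_p$ have finite dimensional homogeneous components and do not depend on $(w,q)$.

Take $w=(1,\dots,1)$. Let $S_n$ permute the $z_j$ and the $\e_j$ simultaneously, and let $GL_\ell$ act on the $z_j$ and fix the $\e_j$. Both groups preserve $K$, and all maps in \eqref{res} are equivariant. So for $q\notin\EE_n$ the graded character of $M_q$ equals $\sum_p(-1)^p\,{\rm ch}\,K_p$, which is independent of $q$. Since $0\notin\EE_n$ and $S_n\times GL_\ell$ is reductive, $M_q\cong M_0$. Statements (1) and (2) follow by duality from the case $q=0$, recalled in the introduction.\qed

For the corollaries we use the following lemma. We write $x_T=\prod_{j\in T}x_j$.

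\begin{lemm}\label{basis}
Let $\ell=1$ and let $(w,q)$ be admissible.
\begin{itemize}\parskip-3pt
\item[\rm(1)] The monomials $x_1^{c_1}\cdots x_n^{c_n}$ with $0\le c_j\le n-j$ form a basis of $M(w,q)$.
\item[\rm(2)] For $T\subset[n]$, the image of $x_TR$ in $M(w,q)$ has codimension $|T|\,(n-1)!$.
\end{itemize}
\end{lemm}
\pf By \eqref{res}, $\dim M(w,q)=\dim M_0=n!$. For (1) it is therefore enough to prove spanning. We use induction on $n$, the case $n=0$ being trivial.

The ideals $R_i=x_1\cdots x_iR$, $0\le i\le n$, are stable under all $P_a$. Let $F_i$ be the image of $R_i$ in $M(w,q)$. If $f$ is homogeneous of degree $e$, then
$$
\dd(f\omega)=\big(w_{[n]}+q(n+e)\big)\,x_1\cdots x_nf .
$$
So $R_n\subset\dd K_1$. As $\Theta R_n=R_n$, Lemma \ref{theta} gives $F_n=0$.

Multiplication by $x_1\cdots x_{i-1}$ identifies $\C[x_j\mid j\ne i]$ with $R_{i-1}/R_i$. Under this identification the $P_a$ become the operators \eqref{Pw} in $n-1$ variables, with weights
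$$
w'_j=w_j+q\quad(j<i),\qquad w'_j=w_j\quad(j>i).
$$
The pair $(w',q)$ is admissible by Definition \ref{adm}, and $F_{i-1}/F_i$ is a quotient of $M(w',q)$. By induction, $F_{i-1}/F_i$ is spanned by the $(n-1)!$ monomials with
$$
1\le c_j\le n-j\quad(j<i),\qquad c_i=0,\qquad 0\le c_j\le n-j\quad(j>i).
$$
This proves (1). Since the total dimension is $n!$, each of the $n$ quotients $F_{i-1}/F_i$ has dimension exactly $(n-1)!$. This gives (2) for $T=\{1,\dots,i\}$, and the general case follows by renumbering the points.\qed

\noindent{\it Proof of Corollary \ref{cor1}.~}The first assertion is Lemma \ref{basis}(1) with $w=(1,\dots,1)$. For the second, note that the operators \eqref{wood} preserve each summand of
$$
\Q[x_1,\dots,x_n]=\bigoplus_{T\subset[n]}x_T\,\Q[x_j\mid j\in T].
$$
On the summand indexed by $T$ they act as the operators $P_{x^k}$ in $|T|$ variables with $q=1$. Extend scalars to $\C$ and apply the first assertion, with the variables in reverse order.\qed

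\noindent{\it Proof of Corollary \ref{cor2}.~}Denote the quotient by $N_q$. The invariants of $G=G(m,r,n)$ are generated by the power sums $\sum_jx_j^{km}$ and by $(x_1\cdots x_n)^{m/r}$. So $N_0$ is the coinvariant algebra of $G$.

Put $X_j=x_j^m$. Then $R$ is the direct sum of the spaces $x^c\,\C[X_1,\dots,X_n]$ with $c\in\{0,\dots,m-1\}^n$. On the summand indexed by $c$, the operator $P_{x^{km}}$ acts as
$$
\sum_jX_j^k\Big(1+qc_j+qm\,X_j\frac{\partial}{\partial X_j}\Big).
$$
These are the operators \eqref{Pw} for the pair $\big((1+qc_j)_j,\,qm\big)$, which is admissible because $q\notin\EE_n$. The monomial ideal $(x_1\cdots x_n)^{m/r}R$ meets this summand in $x^cX_{T(c)}\C[X_1,\dots,X_n]$, where $T(c)=\{j\mid c_j<m/r\}$. By Lemma \ref{basis}(2),
$$
\dim N_q=(n-1)!\sum_c|T(c)|=n!\,m^n/r\quad\mbox{for all }q\notin\EE_n .
$$

The multiplicity of a given irreducible $G$-module in a given degree of $N_q$ is the corank of a matrix whose entries are polynomials in $q$. It therefore takes its minimum for all but finitely many $q$. As $\C$ is uncountable, all these minima are attained at a single $q_0\notin\EE_n$. For any $q\notin\EE_n$ we have $\dim N_q=\dim N_{q_0}$, so all multiplicities at $q$ are minimal as well. Hence $N_q\cong N_{q_0}\cong N_0$.\qed

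\noindent{\it Proof of Proposition \ref{sharp}.~}The part of degree zero in $y_1,\dots,y_n$ of the space $M_q$ for $\ell=2$ is the space $M_q$ for $\ell=1$. So let $\ell=1$. Replacing $(1,b)$ by $(2,2b)$ if necessary, we may assume $s\ge2$.

For an $s$-element set $T\subset[n]$ and $j\in T$, define a linear form $\varphi_{T,j}$ on the polynomials of degree $b$ as follows. Its value on a monomial $x^c$ is $1+qc_j$ if $x^c$ involves only variables indexed by $T$, and is zero otherwise. If $x^c$ has degree $b-k$ and involves only such variables, then
$$
\varphi_{T,j}(P_{x^k}x^c)=\sum_{i\in T}(1+qc_i)(1+qc_j+qk\delta_{i,j})=(1+qc_j)(s+qb)=0 .
$$
For the other monomials of degree $b-k$ the left side vanishes trivially. Thus $\varphi_j=\sum_{T\ni j}\varphi_{T,j}$ is a linear form on the component of degree $b$ of $M_q$.

The group $S_n$ permutes $\varphi_1,\dots,\varphi_n$. Their sum is zero because $s+qb=0$, and $\varphi_1(x_2^b)=\binom{n-2}{s-2}\ne0$. So they span a copy of the reflection representation, which therefore occurs in $M_q$ in degree $b\ge n$. In $M_0$ it occurs only in the degrees $1,\dots,n-1$, the exponents of $S_n$.\qed

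\small
\begin{thebibliography}{CNM}\parskip0pt

\bibitem[BBT]{BBT} F. Bergeron, N. Borie, N. M. Thi\'ery, Deformed diagonal harmonic polynomials for complex reflection groups, in: FPSAC 2011, {\it Discrete Math. Theor. Comput. Sci. Proc.}, 2011.

\bibitem[BGW]{BGW} F. Bergeron, A. Garsia, N. Wallach, Harmonics for deformed Steenrod operators, in: FPSAC 2010, {\it Discrete Math. Theor. Comput. Sci. Proc.}, 2010.

\bibitem[CNM]{CNM} F. J. Castro-Jim\'enez, L. Narv\'aez-Macarro, D. Mond, Cohomology of the complement of a free divisor, {\it Trans. Amer. Math. Soc.} {\bf 348} (1996), 3037--3049.

\bibitem[C]{C} C. Chevalley, Invariants of finite groups generated by reflections, {\it Amer. J. Math.} {\bf 77} (1955), 778--782.

\bibitem[DM]{DM} M. D'Adderio, L. Moci, On a conjecture of Hivert and Thi\'ery about Steenrod operators, {\it J. Algebra} {\bf 354} (2012), 158--179.

\bibitem[FF]{FF} B. L. Feigin, D. B. Fuchs, Homology of the Lie algebra of vector fields on the line, {\it Funct. Anal. Appl.} {\bf 14} (1980), 201--212.

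\bibitem[H1]{H1} M. Haiman, Hilbert schemes, polygraphs and the Macdonald positivity conjecture, {\it J. Amer. Math. Soc.} {\bf 14} (2001), 941--1006.

\bibitem[H2]{H2} M. Haiman, Vanishing theorems and character formulas for the Hilbert scheme of points in the plane, {\it Invent. Math.} {\bf 149} (2002), 371--407.

\bibitem[HT]{HT} F. Hivert, N. M. Thi\'ery, Deformation of symmetric functions and the rational Steenrod algebra, in: {\it Invariant Theory in All Characteristics}, CRM Proc. Lecture Notes {\bf 35}, Amer. Math. Soc., 2004, 91--125.

\bibitem[PS]{PS} C. Peskine, L. Szpiro, Dimension projective finie et cohomologie locale, {\it Publ. Math. IH\'ES} {\bf 42} (1973), 47--119.

\bibitem[R]{R} G. S. Rinehart, Differential forms on general commutative algebras, {\it Trans. Amer. Math. Soc.} {\bf 108} (1963), 195--222.

\bibitem[SXX]{SXX} Y. Su, C. Xia, Y. Xu, Classification of quasifinite representations of a Lie algebra related to Block type, arXiv:1210.7132.

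\bibitem[W1]{W1} R. M. W. Wood, Differential operators and the Steenrod algebra, {\it Proc. London Math. Soc.} {\bf 75} (1997), 194--220.

\bibitem[W2]{W2} R. M. W. Wood, Problems in the Steenrod algebra, {\it Bull. London Math. Soc.} {\bf 30} (1998), 449--517.

\bibitem[W3]{W3} R. M. W. Wood, Hit problems and the Steenrod algebra, lectures at the summer school {\it Interactions between Algebraic Topology and Invariant Theory}, University of Ioannina, 2000.

\end{thebibliography}
\end{document}
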